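\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Hall Plateaus in Fractional Chern Insulators]{Hall Plateaus\\ in Disordered Fractional Chern Insulators}
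\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional fractional Chern insulators with a positive density of strong random impurities. We treat a class of Abelian hosts which realizes every rational Hall conductance, arbitrary weak short-range perturbations of the host, and dilute impurities with generic local couplings. We prove that the Hall conductance has a plateau. As the chemical potential runs through an interval, the charge density increases continuously and strictly, while the linear response coefficient stays exactly at its fractional value. Nothing is assumed about a spectral gap, a mobility gap or the level statistics of the disordered system. The proof is a multiscale construction of the ground state, in which each cluster of impurities may bind any anyon.
\end{abstract}

\maketitle

\section{Introduction}

In the fractional quantum Hall effect \cite{TSG}, the Hall conductance takes a rational value and keeps it while the electron density varies over an interval. The second fact, the plateau, is what makes the first one observable. Laughlin's explanation \cite{La} is that the added charge enters as fractionally charged quasiparticles, which the impurities hold in place.

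The mathematical theory has concentrated on the value. After the work of Hastings and Michalakis \cite{HM}, Koma \cite{Ko2} obtained a fractional value, with no flux average, from a spectral gap above a degenerate ground state. The hypotheses have since been recast in several ways \cite{BBDF,KS,BCFO,Dr}. Gapped phases have also been constructed, for weakly interacting band insulators \cite{GMP,MMMTW} and for Laughlin's state on the sphere in a weak potential \cite{OAI}. See also \cite{BGP} for a gauged Chern insulator.

A plateau is out of reach of such results, because the system must be compressible along it. Without interactions, plateaus follow from Anderson localization \cite{Ku,BES,AG,Ko1}, and the value is an integer. The combination of disorder and interactions is singled out as an open problem in \cite{Ko1,PMG}. Localization of an interacting ground state is known for special systems, such as the random transverse-field Ising model \cite{CKP} and a quasi-periodic fermion chain \cite{Ma}.

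Here we prove that fractional plateaus exist and are stable under all weak short-range perturbations of the host. We switch the impurities on in clusters, scale by scale, as in the method of Fr\"ohlich and Spencer \cite{FS}. Between two scales we apply local rotations of the kind used in \cite{BHM,Im}. Resonances are controlled by a many-body analogue of Wegner's estimate \cite{We}, based on the concavity of the ground-state energy in the couplings, as in \cite{AW}.

Three difficulties are particular to the fractional effect. First, a cluster may bind an anyon, and then no local operator produces the new ground state from the old one. Second, a single anyon cannot be removed locally, so that stability under local operations need not determine the state. We move anyons away along paths which avoid the impurities, and we use stationarity to dispose of the last one. Third, the frame in which the host looks simple does not respect charge conservation. We must therefore show that charge-conserving disorder still lifts every degeneracy.

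The plan is the following. Section~\ref{sec:model} contains the model and the results, and Sec.~\ref{sec:LR} defines the conductance. Two decay estimates are proved in Sec.~\ref{sec:decay}. The multiscale construction occupies Sec.~\ref{sec:insert}, and its probability estimates Sec.~\ref{sec:wegner}. The ground state and its response functions are studied in Secs.~\ref{sec:state} and \ref{sec:corr}, and Sec.~\ref{sec:proof} concludes the proof of the main theorem. The appendices contain two technical arguments and the construction of the hosts.

\section{Lattice Hall Systems with Impurities}
\label{sec:model}

We write $|x|$ for the maximum norm of $x=(x^{(1)},x^{(2)})\in\ze^2$, $X^s$ for the set of sites within distance $s$ of $X$, and $\Lambda(x,s):=\{x\}^s$. Paths and connected sets refer to nearest-neighbor bonds.

Fix an integer $g\ge2$. Each bond $b$ carries a clock with values $E_b\in\{0,\dots,g-1\}$ and cyclic shift $U_b$. A site owns the two bonds which leave it in the positive directions. It also carries \emph{matter}, namely finitely many fermion modes and a spin. Let $D$ be the dimension of the state space of a site. The charge $n_x$ is a nonconstant integer-valued function of the basis state at $x$, the same for all $x$. We put $Q(X):=\sum_{x\in X}n_x$. A local operator is \emph{neutral} if it is even in the fermions and conserves the total charge.

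The Hamiltonian is the formal sum of neutral Hermitian terms
\begin{equation}\label{ham}
H=H_{\rm host}+\sum_X\Phi_X-\mu\sum_xn_x+\sum_{x\in S}V_x
+\lambda\sum_{X\cap S\ne\emptyset}e^{-\kappa|X|}\sum_j\xi_{X,j}O_{X,j}.
\end{equation}
Its ingredients are these.
\begin{itemize}
\item $H_{\rm host}$ is translation invariant and of finite range.
\item $\Phi$ is translation invariant, with $\sum_{X\ni0}e^{\diam X}\nm{\Phi_X}\le u$.
\item Each site belongs to the impurity set $S$ with probability $\varepsilon$.
\item The $V_x$ are identically distributed on-site operators with $\nm{V_x}\le v_0$. The main example is a random potential $v_xn_x$.
\item The last sum runs over finite connected sets $X$. The $O_{X,j}$ are the operators $|I\rangle\langle I|$, $|I\rangle\langle J|+{\rm h.c.}$ and $i|I\rangle\langle J|+{\rm h.c.}$, where $\{I,J\}$ is a pair of distinct basis states on $X$ of equal charge and parity. The $\xi_{X,j}$ are uniform on $[-1,1]$, $0<\lambda\le1$, and $\kappa\ge2\log D+10$.
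\end{itemize}
All random variables are independent. The last two sums are the \emph{impurity terms}. Thus an impurity is a generic defect with exponential tails. Formal sums are identified when they generate the same dynamics.

To describe the hosts, we use the toric code \cite{Ki} as a frame of reference. The \emph{label} of $x$ is the joint value of three commuting observables: $(\dv E)_x$ modulo $g$, the oriented product of the $U_b$ around the plaquette with lower left corner $x$, and the basis state of the matter at $x$. We call the first two the electric and the magnetic label. For $Y\subset\ze^2$, let $\cB_Y$ be the algebra generated by
\begin{itemize}
\item the labels and the matter operators at the sites of $Y$,
\item the $U_b$ for which both ends of $b$ are in $Y$,
\item the $e^{2\pi iE_b/g}$ for which both plaquettes at $b$ have their lower left corner in $Y$.
\end{itemize}
In each of the last two cases, the owner of $b$ lies in $Y$. Hence the algebras of disjoint sets commute, in the graded sense. Support in the sense of $\cB$ differs from ordinary support by at most one lattice spacing.

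A \emph{reference} is a choice of a label for each site. Given a reference, let $\chi_x$ be the projection onto the other labels at $x$, and $\Pi_Y:=\prod_{x\in Y}(1-\chi_x)$. A \emph{normal form} is a sum over rectangles $B$ and sites $x$,
\begin{equation}\label{normal}
N=\sum_Bp_B+\sum_x\gamma_x\chi_x,\qquad p_B\ge0,\quad p_B\Pi_B=0,\quad0<\gamma_x\le1,
\end{equation}with even $p_B\in\cB_B$. The $p_B$ need not commute.

\begin{defn}\label{def}
The host is \emph{admissible} if there are a constant $\ell_*$ and an automorphism $\tau_0$, commuting with translations and fermion parity, with the following properties.
\begin{enumerate}
\item If $A$ is supported in $\Lambda(y,s)$, $s\ge1$ and $t\ge\ell_*s$, then $\tau_0^{\pm1}(A)$ is within $\ell_*e^{-t/\ell_*}\nm A$ of an operator supported in $\Lambda(y,t)$.
\item $\tau_0(H_{\rm host})$ is a translation-invariant normal form, with a constant reference, and $\sum_{B\ni0}\nm{p_B}e^{\diam B/\ell_*}<\infty$.
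\end{enumerate}
\end{defn}

The automorphism $\tau_0$ is not required to conserve charge. On a torus we keep the terms of \eqref{ham} whose diameter is less than half the side, and the ground state means the normalized trace on the lowest eigenspace. The Hall conductance $\sigma_{12}$ is defined in \eqref{sigma} below. Our main result is:

\begin{thm}\label{thm:main}
For an admissible host, there are $u_0,v_1>0$ such that for all $v_0,\lambda,\kappa$ there is $\varepsilon_0>0$ with the following properties. Let $u\le u_0$, $|\mu|\le u_0$ and $0<\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] The ground states on growing tori converge locally, in probability, to a state $\omega_\mu$.
\item[(ii)] Almost surely there is $C<\infty$ such that
\[
|\omega_\mu(AB)-\omega_\mu(A)\omega_\mu(B)|\le C\nm A\nm B\exp(-|x-y|^{1/2})
\]
whenever $|x|,|y|\le|x-y|^{10}$ and the even operators $A$ and $B$ are supported within distance $|x-y|^{1/2}$ of $x$ and $y$, respectively.
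\item[(iii)] Almost surely $\sigma_{12}$ exists and equals the Hall conductance of the pure host.
\item[(iv)] Suppose that the support of the law of $V_x$ contains $vn_x$ for all $|v|\le v_1$. Then the density $\rho(\mu):=\mathbb E\,\omega_\mu(n_0)$ is continuous and strictly increasing on $[-u_0,u_0]$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:host}
For every rational $\nu$, there is an admissible host with $\sigma_{12}=\nu/2\pi$. It can be chosen so that, as for electrons, fermionic states have odd charge and bosonic states have even charge.
\end{thm}

So for every rational $\nu$ there are systems whose Hall conductance is exactly $\nu e^2/h$ throughout an interval of densities.

\begin{rem}
Two restrictions should be kept in mind. The first is $\lambda>0$. The proof allows $\lambda$ to be as small as $\exp(-\varepsilon^{-c})$, for some $c>0$ and small $\varepsilon$, but we do not prove the theorem for a random potential alone. The second is that admissible hosts are in the phase of the toric code once charge conservation is ignored. They include a host with $\nu=1/3$ and quasiparticles of charge $1/3$, but not the chiral Laughlin state itself.
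\end{rem}

\section{Currents and Linear Response}
\label{sec:LR}

We use the definition of the Hall conductance in \cite{Ko2}. A unit voltage is switched on adiabatically in the square $\Gamma_{\mathcal M}=[-\mathcal M,\mathcal M]\times[0,2\mathcal M]$, and the current is measured through a segment which crosses its lower side. Write $H=\sum_XH_X$ and
\[
j_X^{(a)}:=i\bigl[H_X,Q(X\cap\{x^{(a)}\ge0\})\bigr],\qquad
J_{\mathcal N}:=\sum_{X\subset\Lambda(0,\mathcal N)}j_X^{(1)},\qquad
J(\Gamma_{\mathcal M}):=i[H,Q(\Gamma_{\mathcal M})].
\]
A \emph{ground state} on $\ze^2$ is a state $\omega$ with $\omega(A^*[H,A])\ge0$ for all local $A$. Let $\Omega$ and $\bH\ge0$ be the vector and the Hamiltonian of its GNS representation. The response coefficient is
\begin{equation}\label{kubo}
\begin{split}
\tilde\sigma(\eta,\mathcal M,\mathcal N)&:=i\int_{-\infty}^0ds\;se^{\eta s}\,
\omega\bigl([J_{\mathcal N},e^{isH}J(\Gamma_{\mathcal M})e^{-isH}]\bigr)\\
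&\phantom{:}=-2\,{\rm Im}\,\langle J_{\mathcal N}\Omega,(\bH-i\eta)^{-2}J(\Gamma_{\mathcal M})\Omega\rangle ,
\end{split}
\end{equation}
and the Hall conductance is
\begin{equation}\label{sigma}
\sigma_{12}:=\lim_{\mathcal N\to\infty}\lim_{\mathcal M\to\infty}\lim_{\eta\downarrow0}\tilde\sigma(\eta,\mathcal M,\mathcal N).
\end{equation}

We use the Lieb--Robinson bound in the following form \cite{NSY}. An even, exponentially decaying interaction generates a dynamics under which, at bounded times, an operator $A$ supported in $\Lambda(y,s)$ stays within $Cs^2e^{-c(t-s)}\nm A$ of an operator supported in $\Lambda(y,t)$. It follows that \eqref{kubo} is continuous under local convergence of the state and of the couplings. By Theorem~\ref{thm:main}(i), it is then the limit of the same quantity on tori.

\section{Decay Estimates for Normal Forms}
\label{sec:decay}

Fix a reference. The operators of $\cB_B$ which shift labels move electric and magnetic labels between the sites of the rectangle $B$. Every closed loop in $B$ is a product of elementary loops, which are labels. Therefore each configuration of labels on $B$ defines a minimal projection of $\cB_B$. Two configurations are connected by an even operator exactly when they lie in the same \emph{sector}, that is, when they have the same total electric label, total magnetic label and parity. In particular, $\Pi_BA\Pi_B=\langle A\rangle\Pi_B$ for $A\in\cB_B$, and this defines the reference state $\langle\cdot\rangle$.

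We represent all operators on the Hilbert space whose orthonormal basis consists of the configurations differing from the reference $|0\rangle$ at finitely many sites. This space contains all $g^2$ anyon sectors. Let $\cK_Y$ be the subspace in which the differences lie in $Y$. The even part of $\cB_B$ acts faithfully on $\cK_B$, as the algebra of all matrices which preserve the sector.

For a sum $\Psi=\sum_B\Psi_B$ of even terms $\Psi_B\in\cB_B$, put
\[
\nm\Psi_a:=\sup_x\sum_{B\ni x}e^{a\diam B}\nm{\Psi_B}.
\]
We shall mark certain squares as \emph{zones}. Let $d(x,y)$ be the least number of steps of a path from $x$ to $y$, where steps inside a zone are not counted. We will always have
\begin{equation}\label{db}
|x-y|/2-b\le d(x,y)\le2|x-y|
\end{equation}
for some $b$. Let $d(B)$ be the diameter of $B$ for $d$. A normal form is \emph{$m$-stiff} if
\begin{equation}\label{stiff}
\sum_{B\ni x}\nm{p_B}\bigl(e^{m\,d(B)}-1\bigr)\le\gamma_x/2\quad\text{for all }x.
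\end{equation}
This allows $\gamma_x$ to be extremely small inside the zones. We write $N_Z$ for the sum of the terms of $N$ contained in $Z$.

A \emph{local operation} maps a state $\varrho$ to $\sum_\sigma\varrho(K_\sigma^*\,\cdot\,K_\sigma)$, where the $K_\sigma$ are local, have definite parity, and satisfy $\sum_\sigma K_\sigma^*K_\sigma=1$. It cannot lower the energy of a ground state. Local resetting was used for invertible states in \cite{BDDF}. The next lemma allows for anyons, and its decay rate does not depend on $\min_x\gamma_x$.

\begin{lem}\label{lem:clean}
Let $N$ be $m$-stiff, let $Z$ be a rectangle or $\ze^2$, and let $\nm V_0<\infty$. Suppose that no local operation lowers the energy $N_Z+V$ of the state $\varrho$ by more than $\delta$. Let $\Gamma$ be a finite connected set, $y_0\in\Gamma$, and $c_0$ the total norm of the terms of $N_Z$ which contain $y_0$. Then
\[
\sum_{x\in\Gamma\cap Z}\gamma_x\varrho(\chi_x)\le2\delta+4\sum_B\nm{V_B}e^{-m\,d(B,\Gamma)}+2c_0 .
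\]
\end{lem}

\begin{proof}
The set $Y_t:=\{x:d(x,\Gamma)\le t\}$ is finite and connected. Measure the labels on $Y_t$, reset the matter, and move all electric and magnetic deviations to $y_0$ along a spanning tree. This is a local operation in $\cB_{Y_t}$. The resulting state $\varrho_t$ agrees with $\varrho$ on even operators in $\cB_{Y_t^c}$, and $\varrho_t(\chi_x)=0$ for $x\in Y_t\setminus\{y_0\}$. Since $0\le p_B\le\nm{p_B}\sum_{x\in B}\chi_x$,
\[
(\varrho-\varrho_t)(N_Z)\ge\sum_{x\in Y_t}\gamma_x\varrho(\chi_x)
-\sum_{B\cap Y_t\ne\emptyset}\nm{p_B}\sum_{x\in B\setminus Y_t}\varrho(\chi_x)-c_0,
\]
where all sums are restricted to $Z$. Integrate against $me^{-mt}dt$ over $t\ge0$, and put $w(x):=e^{-m\,d(x,\Gamma)}$. The first sum gives $\sum_x\gamma_xw(x)\varrho(\chi_x)$. In the second sum, the pair $(B,x)$ gets the weight $\max_Bw-w(x)\le w(x)(e^{m\,d(B)}-1)$. By \eqref{stiff},
\begin{equation}\label{cacc}
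\sum_{x\in\Gamma\cap Z}\gamma_x\varrho(\chi_x)\le2\int_0^\infty me^{-mt}(\varrho-\varrho_t)(N_Z)\,dt+2c_0.
\end{equation}
Finally, $(\varrho-\varrho_t)(N_Z)\le\delta+2\sum_{B\cap Y_t\ne\emptyset}\nm{V_B}$ by hypothesis.
\end{proof}

\begin{lem}\label{lem:res}
Let $N$ be $m$-stiff with $\gamma_x\ge\gamma$. Let $B\subset Z$ be rectangles and $A\in\cB_B$ even. Let $\varphi\in\cK_Z$ be the solution of $N_Z\varphi=(A-\langle A\rangle)|0\rangle$ orthogonal to $|0\rangle$. Then $\varphi$ lies in the sector of $|0\rangle$, $\nm\varphi\le\nm A/\gamma$, and
\[
\nm{\chi_y\varphi}\le2\gamma^{-1}e^{mb/2}e^{-m\dist(y,B)/4}\nm A .
\]
\end{lem}

\begin{proof}
The first two claims follow from $N_Z\ge\gamma(1-\Pi_Z)$. Take $\Gamma=\{y\}$, and let $\varrho$ and $\varrho_t$ be the unnormalized functionals of the vectors $\varphi$ and $\Pi_{Y_t}\varphi$. Then $\varrho_t\le\varrho$ on positive even operators in $\cB_{Y_t^c}$, and $\varrho_t(\chi_x)=0$ on $Y_t$. Hence \eqref{cacc} holds with $c_0=0$.

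The vector $\varphi$ minimizes $\langle\varphi,N_Z\varphi\rangle-2\,{\rm Re}\langle v,\varphi\rangle$, where $v=(A-\langle A\rangle)|0\rangle$. If $Y_t$ misses $B$, then $\Pi_{Y_t}v=v$, and therefore $(\varrho-\varrho_t)(N_Z)\le0$. For the other $t$, this difference is at most $\varrho(N_Z)\le\nm A^2/\gamma$. Thus $\gamma\nm{\chi_y\varphi}^2\le2e^{-m\,d(y,B)}\nm A^2/\gamma$, and \eqref{db} gives the claim.
\end{proof}

\section{Inserting the Impurities}
\label{sec:insert}

\subsection{Scales}

We absorb the chemical potential into $\Phi$. For later use, we fix a half-plane $\mathcal D=\{x^{(1)}\le n\}$ with $n\in\ze\cup\{\pm\infty\}$. We keep only the $\Phi_X$ with $X\subset\mathcal D$, and we replace $S$ by $S\cap\mathcal D$. All estimates are uniform in $n$. Put
\[
L_{k+1}=L_k^{3/2},\qquad\ell_k=A_0^{k^2+1},\qquad r_k=100\,\ell_kL_k,\qquad\delta_k=\exp(-L_k^{0.9}).
\]
We choose $A_0$ large, then $L_0$ large, then $u_0$ small, all depending only on the host. In particular, $\ell_k\le L_k^{0.001}$ for all $k$. Then we choose a level $k_0$ with $L_{k_0}$ large compared with $v_0$, $\kappa$ and $(\log1/\lambda)^{1.25}$. Finally, $\varepsilon_0:=L_{k_0}^{-10^5}$. The index $k$ is often dropped, and $\poly$ denotes a factor bounded by a fixed power of $L$.

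The following step reduces the error in a normal form. It is proved in Appendix~\ref{app:elim}.

\begin{prop}\label{prop:elim}
Let $L$ be large and $1/L\le a\le1$. Let $N$ be $16a$-stiff, with $ab\le L/1000$, $\gamma_x\ge e^{-L/1000}$ and $\sum_{B\ni x}\nm{p_B}\le L^{13}$. Let $F$ be Hermitian with $\nm F_a\le e^{-L/2}$. Then there is an automorphism $\alpha$ such that
\[
\alpha(N+F)=N'+F',\qquad\nm{F'}_{a/4}\le\exp(-L^{3/2}),
\]
where $N'$ is an $(a/100)$-stiff normal form with the same reference. The numbers $\gamma_x$ and $\sum_{B\ni x}\nm{p_B}$ change by at most $e^{-L/3}$. For $A\in\cB_{\Lambda(y,s)}$,
\begin{enumerate}
\item $\nm{\alpha(A)-A}\le e^{-L/3}\nm A$ if $s\le L^{20}$;
\item $\alpha^{\pm1}(A)=\sum_iA_i$ with $A_i\in\cB_{\Lambda(y,s_i)}$, $s_i\ge s$, and $\sum_ie^{a's_i/3}\nm{A_i}\le2e^{a's}\nm A$ for $0\le a'\le a$.
\end{enumerate}
\end{prop}

We construct sets $S=S_0\supset S_1\supset\cdots$ of impurities which are still switched off. An impurity term is \emph{pending} at level $k$ if its support meets $S_k$. Let $H_k$ be $H$ without the pending terms, and let $d_k$ be the distance defined by the zones of the levels below $k$.

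\begin{prop}\label{prop:ind}
For each $k$, there are an automorphism $\tau_k$, a reference, and a normal form $N_k$ with the following properties.
\begin{enumerate}
\item[(a)] $\tau_k(H_k)=N_k+F_k$ with $\nm{F_k}_{1/\ell}\le e^{-L}$.
\item[(b)] $N_k$ is $(1/\ell)$-stiff for $d_k$, and $\sum_{B\ni x}\nm{p_B}\le L^{10}$. If $j<k$ is the last level at which $x$ lies in a zone, then $\gamma_x\ge\delta_j^2$. If there is no such level, $\gamma_x$ is at least half its initial value.
\item[(c)] $d_k(x,y)\ge|x-y|/2-L^{0.7}$. If $x\in S_k$, then $d_k(x,y)\ge|x-y|/4$.
\item[(d)] Let $A$ be supported in $\Lambda(y,s)$, with $s\ge1$ and $s\ge\min\{\dist(y,S_k),L^{0.7}\}$. Then for all $t$, $\tau_k^{\pm1}(A)$ is within $\ell e^{s-t/\ell}\nm A$ of an operator supported in $\Lambda(y,t)$.
\end{enumerate}
\end{prop}

At $k=0$, this follows from Definition~\ref{def} and the choice of the constants. Properties (c) and (d) depend only on the geometry of the construction, and are checked in Appendix~\ref{app:geo}. We now assume the proposition at level $k$, draw some consequences, and construct level $k+1$.

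\subsection{Consequences of the induction hypothesis}

By (b) and (c),
\begin{equation}\label{basic}
\gamma_x\ge\gamma_*:=\exp(-2L^{0.6}),\qquad\nm N_{1/(2\ell)}\le\exp(L^{0.71}).
\end{equation}
By (d), if $A$ is supported in $\Lambda(y,L)$, then $\tau_k(A)$ is within $e^{-98L}\nm A$ of $\cB_{\Lambda(y,r)}$.

Let $k\ge k_0$. Assign each pending term $H_X$ to a site $x\in X\cap S_k$. Using the trace-preserving conditional expectations onto $\cB_{\Lambda(x,t)}$, write $\tau_k(H_X)$ as a telescoping sum of \emph{pieces} in $\cB_{\Lambda(x,t)}$, $t=0,1,\dots$. At most $11^s$ connected sets of size $s$ contain $x$. So (d) shows that
\begin{equation}\label{pieces}
\text{the pieces with given $x$ and $t$ have total norm at most }L^{0.01}e^{-t/\ell}.
\end{equation}
The pieces of the terms with $|X|>L$ obey this bound with an additional factor $e^{-L}$.

\begin{lem}\label{lem:solve}
Let $A\in\cB_B$ be even, with $\diam B\le L^2$. There is an even Hermitian $K\in\cB_{B^r}$ with $\nm K\le\nm A/\gamma_*$ and
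\[
\nm{([N,K]-A+\langle A\rangle)\,\Pi_{B^{2r}}}\le e^{-L}\nm A.
\]
\end{lem}

\begin{proof}
Take $\varphi$ from Lemma~\ref{lem:res} with $Z=B^{2r}$. Its projection $\varphi'$ onto $\cK_{B^r}$ differs from it by at most $e^{-20L}\nm A$. Let $K\in\cB_{B^r}$ act on $\cK_{B^r}$ as $|\varphi'\rangle\langle0|+|0\rangle\langle\varphi'|$. Then $[N_Z,K]|0\rangle=N_Z\varphi'$. By \eqref{basic}, the terms of $N-N_Z$ which meet $B^r$ have total norm at most $e^{-20L}$.
\end{proof}

\subsection{Clusters and tests}

A \emph{cluster} of level $k\ge k_0$ is a nonempty set $\cC\subset S_k$ with
\[
\diam\cC\le L^{0.8},\qquad|\cC|\le L^{0.001},\qquad\dist(\cC,S_k\setminus\cC)>L^{1.1}.
\]
Let $x_0$ be its lexicographically first site, $Z:=\Lambda(x_0,100r)$ and $Z^-:=\Lambda(x_0,50r)$. Let $V_\cC$ be the sum of the pieces with $t\le r$ of the pending terms which meet $\cC$ and have $|X|\le L$. Put
\[
T:=N_Z+V_\cC,
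\]
and let $e$ be its lowest eigenvalue on $\cK_Z$. The cluster \emph{passes} if $e$ is simple and the next eigenvalue is at least $e+\delta$. Note that this test compares all anyon sectors. We obtain $S_{k+1}$ by removing the passing clusters, and each of them defines a zone $\Lambda(x_0,200r)$ of level $k$. For $k<k_0$, there are no clusters and $S_{k+1}=S_k$.

Let $\psi\in\cK_Z$ be a unit vector with $\langle\psi,T\psi\rangle\le e+\delta'$. Suppose that $y\in Z$ is joined to a site $y_0\notin Z$ by a path $\Gamma$ at distance at least $s$ from $\cC$. By (c), a piece with radius $t$ has $d$-distance at least $s/4-2t$ from $\Gamma$. Lemma~\ref{lem:clean}, with $c_0=0$, and \eqref{pieces} give
\begin{equation}\label{local}
\gamma_y\nm{\chi_y\psi}^2\le2\delta'+Le^{-s/(16\ell)}.
\end{equation}

\subsection{The induction step}

Let $\cC$ pass, and let $\psi$ be the ground state of $T$. For $y\in Z\setminus Z^-$, use \eqref{local} with $\delta'=0$ and a ray directed away from $x_0$. This shows that $\psi$ is within $e^{-100L}$ of a unit vector in $\cK_{Z^-}$ of the same sector.

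Change the reference at $x_0$ so that the new reference vector $|0'\rangle$ lies in that sector. This is where the cluster acquires its anyon. There is then an even unitary $W=W_2W_1$ with
\[
W|0'\rangle=\psi,\qquad W_1\in\cB_{Z^-},\qquad W_2\in\cB_Z,\qquad\nm{W_2-1}\le2e^{-100L}.
\]
For the new reference, $W^*TW-e\ge\delta(1-\Pi_Z)$. Hence
\begin{equation}\label{newp}
W^*TW-e=p_Z+\frac{\delta}{|Z|}\sum_{x\in Z}\chi_x,\qquad p_Z\ge0,\quad p_Z\Pi_Z=0,\quad\nm{p_Z}\le L^{12.5}.
\end{equation}

Conjugate $\tau_k(H_{k+1})$ by the unitaries $W$ of all passing clusters. Their supports are disjoint. Define a normal form $\tilde N$ from $N_k$ as follows. For each passing cluster, replace $N_Z$ by the right side of \eqref{newp}, and delete the other $p_B$ which meet $Z^-$. The remainder $\tilde F$ consists of
\begin{itemize}
\item the conjugate of $F_k$;
\item the conjugates of the newly released pieces with $t>r$ or $|X|>L$;
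\item the conjugates of the deleted $p_B$, all of which have diameter at least $50r$;
\item the changes of the retained $p_B$ under conjugation.
\end{itemize}
A retained $p_B$ commutes with every $W_1$, so its change is at most $4|B|e^{-100L}\nm{p_B}$. Put $a:=10^{-8}/\ell$. Conjugation enlarges a rectangle by at most $200r$ on each side, which costs at most a factor $e^{L/100}$ in $\nm\cdot_a$. So (a), \eqref{basic} and \eqref{pieces} give $\nm{\tilde F}_a\le e^{-L/2}$.

Next, $\tilde N$ is $1/(8\ell)$-stiff for $d_{k+1}$. For $x$ outside the squares $Z$, the left side of \eqref{stiff} has only decreased. For $x\in Z$, the rectangles inside the zone have $d_{k+1}(B)=0$. The others have diameter at least $100r$, and by \eqref{basic} they contribute less than $e^{-L}\le\delta/(2|Z|)$.

By Appendix~\ref{app:geo}, $d_{k+1}$ obeys \eqref{db} with $b=802r$, so that $ab\le L/1000$. We may therefore apply Proposition~\ref{prop:elim} to $\tilde N+\tilde F$. This defines $\tau_{k+1}$, $N_{k+1}$ and $F_{k+1}$, and proves (a) and (b) at level $k+1$.

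All choices are made measurably and covariantly under translations. The only exception is a periodic tiling in Appendix~\ref{app:elim}, which we shift at each level by an independent uniform vector. The law of the whole construction is then invariant under vertical translations.

\section{A Wegner Estimate for the Ground State}
\label{sec:wegner}

The construction up to level $k$ uses $\xi_{X,j}$ only if $X$ misses $S_k$ or $|X|\le L_{k-1}$. Whether a variable is used is decided before its value is read. So, conditionally on $S$, the $V_x$, the tilings and the variables read so far, the unread $\xi_{X,j}$ are still independent and uniform. Different clusters of level $k$ read disjoint sets of them.

\begin{prop}\label{prop:wegner}
Conditionally on this history, the clusters of level $k$ fail independently, each with probability at most $\exp(-L^{0.85})$.
\end{prop}

\begin{proof}
Suppose that $\cC$ fails. There are then orthonormal eigenvectors $\psi_1,\psi_2$ of $T$ with eigenvalues $e_1,e_2\le e+\delta$. Let $\cV\subset\cK_Z$ be the spectral subspace of $T$ for $[e,e+\delta^{0.2}]$. The \emph{spread} of a Hermitian operator is the difference between its largest and smallest expectation in unit vectors of $\cV$. We shall find an operator $\tau_k(O_{X,j})$ with a sizable spread. Put $c:=\exp(-L^{0.002})$.

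\smallskip
\emph{Step 1. The vectors of $\cV$ are concentrated near $\cC$.} Start from the squares $\Lambda(x,s')$, $x\in\cC$, and repeatedly replace two overlapping or adjacent squares by a smallest square containing both. We end with at most $|\cC|$ separated squares, each of side at most $|\cC|(2s'+1)$. Their complement is connected.

Consequently, a site $y$ with $s:=\dist(y,\cC)\ge L^{0.05}$ is joined to $Z^c$ by a path at distance at least $s/(3|\cC|)$ from $\cC$. Also $\gamma_y\ge\exp(-s^{0.9})$ by (b), because zones of level $j<k$ are at distance at least $L_j^{1.1}/2$ from $S_k$. So \eqref{local} gives
\begin{equation}\label{conc}
\nm{\chi_y\psi}^2\le\delta^{0.19}+\exp(-s^{0.93})\qquad\text{for unit vectors }\psi\in\cV.
\end{equation}
Let $Y$ be the union of the merged squares for $s'=L^{0.05}$. Then $Y\subset\cC^{L^{0.06}}$, and every unit vector of $\cV$ is within $\exp(-L^{0.04})$ of $\cK_Y$.

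\smallskip
\emph{Step 2. An operator which separates two vectors.} On $\cK_Y$, the even part of $\cB_Y$ acts as a full block-diagonal algebra. The blocks are indexed by the parity and by the total electric and magnetic labels of each square, so there are at most $2g^{2|\cC|}$ of them. Choose the block in which $\psi_1$ has the largest component. Let $O\in\cB_Y$ be an even Hermitian operator of norm one which acts on $\cK_Y$ as the projection onto this component. Some unit vector $\psi'$ in the span of $\psi_1,\psi_2$ is orthogonal to the component. The expectations of $O$ in $\psi_1$ and $\psi'$ differ by at least $2c$.

Expand $O$ in at most $D^{2|Y^1|}$ products of on-site matrix units, where $|Y^1|\le L^{0.13}$. Apply (d) to each factor, with $s=L^{0.07}$ and $t=L^{0.2}$. Then $\tau_k^{-1}(O)$ is within $\exp(-L^{0.18})$ of its conditional expectation $O'$ onto the operators supported in $Y':=\cC^{2L^{0.2}}$. The operator $O'$ is even and Hermitian, with norm at most one, but it need not be neutral.

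\smallskip
\emph{Step 3. A nearly conserved charge.} Let $\Lambda':=\Lambda(x_0,70r)$. By (d), $\tau_k(Q(\Lambda'))$ is within $e^{-90L}$ of a Hermitian $G\in\cB_{\Lambda(x_0,71r)}$, and the difference has exponential tails. By (a), \eqref{basic} and \eqref{pieces}, the terms of $\tau_k(H)-T$ which meet the support of $G$ have total norm at most $\poly\cdot e^{-L}$. Hence
\[
[T,G]=\tau_k\bigl([H,Q(\Lambda')]\bigr)+O(e^{-L/2})=\sum_iA_i+O(e^{-L/2}).
\]
Here $A_i\in\cB_{\Lambda(y_i,r)}$, the $y_i$ lie on the boundary of $\Lambda'$, and $\sum_i\nm{A_i}\le\poly$. For the second equality we used that $H$ conserves charge term by term.

Let $K_i$ be given by Lemma~\ref{lem:solve} for $A_i$, and put $G':=G-\sum_iK_i$. By \eqref{local} with $\delta'=\delta$, the vectors $\psi_1,\psi_2$ lie in the range of each $\Pi_{\Lambda(y_i,3r)}$, up to $\delta^{0.45}$. Therefore
\[
[T,G']\psi_j=\sum_i\langle A_i\rangle\psi_j+O(\delta^{0.4}),\qquad j=1,2.
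\]
Since $\langle\psi_j,[T,G']\psi_j\rangle=0$, the constant $\sum_i\langle A_i\rangle$ is itself $O(\delta^{0.4})$. Thus $\nm{(T-e_j)G'\psi_j}=O(\delta^{0.4})$, and
\begin{equation}\label{inV}
\dist(G'\psi_j,\cV)=O(\delta^{0.2}).
\end{equation}

\smallskip
\emph{Step 4. A neutral operator with a large spread.} Put $O'_\theta:=e^{i\theta Q(\Lambda')}O'e^{-i\theta Q(\Lambda')}$. Its average $O''$ over $\theta\in[0,2\pi]$ is neutral and supported in $Y'$. Suppose that $\tau_k(O'')$ has spread less than $c$. Then the expectation of $\tau_k(O'_\theta)$ varies by at least $c/3$ in one of the vectors $\psi_1,\psi'$, which we call $\psi$. Its derivative is at least $c/20$ in modulus for some $\theta$.

The $K_i$ commute with $\tau_k(O'_\theta)$ up to $e^{-L}$. Hence $|\langle\psi,[G',\tau_k(O'_\theta)]\psi\rangle|\ge c/21$, and
\[
\nm{(G'-\langle\psi,G'\psi\rangle)\psi}\ge c/42 .
\]
By \eqref{inV}, the compression of $G'$ to $\cV$ has standard deviation at least $c/50$ in $\psi$. So $G'$ has spread at least $c/50$.

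By \eqref{local}, the $K_i$ have total spread at most $\delta^{0.05}$. If $y\in\Lambda'$ and $|y-x_0|\ge2L^{0.8}$, then $\tau_k(n_y)$ has spread at most $\exp(-L^{0.7})$. This follows from \eqref{conc} and from (d) with $s=L^{0.7}$ and $t=L^{0.75}$. Consequently, $\tau_k(n_y)$ has spread at least $c/L^2$ for some $y\in\Lambda(x_0,2L^{0.8})$.

In either case, we have found a neutral operator, $O''$ or $n_y$. It is supported in a connected set $X$ with
\begin{equation}\label{Xclass}
X\cap\cC\ne\emptyset,\qquad L^{0.8}\le|X|\le L^{0.81}.
\end{equation}
Expanding it in the $O_{X,j}$, we find $j$ such that $\tau_k(O_{X,j})$ has spread at least $\exp(-L^{0.82})$.

\smallskip
\emph{Step 5. Concavity.} Fix $X$ satisfying \eqref{Xclass} and fix $j$. The variable $\xi=\xi_{X,j}$ has not been read. With the other variables fixed, $T=T_0+\xi T_1$, where $\nm{T_1}\le1$ and $T_1=\lambda e^{-\kappa|X|}(\tau_k(O_{X,j})+O(e^{-L}))$. The function $e(\xi)$ is concave and $1$-Lipschitz on $\mathbb R$. Hence, for $h>0$,
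\[
\int_{\mathbb R}\bigl[2e(\xi)-e(\xi+h)-e(\xi-h)\bigr]\,d\xi\le2h^2,
\]
and the integrand is nonnegative.

On the event found in Step 4, $T_1$ has spread at least $\zeta:=\exp(-L^{0.83})$. Use the two extremal vectors of $\cV$ as trial states at $\xi\pm h$, with $h=4\delta^{0.2}/\zeta$. The integrand is then at least $h\zeta-2\delta^{0.2}=2\delta^{0.2}$. So the event has probability at most $8\delta^{0.2}/\zeta^2$. There are at most $\exp(L^{0.82})$ pairs $(X,j)$, and the claim follows.
\end{proof}

\begin{cor}\label{cor:prob}
For $k\ge k_0$ and every $x$, we have $\mathbb P(x\in S_k)\le L_k^{-10^5}$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:wegner}, we may introduce independent coins $(k,x)$, independent of $S$, which show heads with probability $\exp(-L_k^{0.85})$, such that the coin $(k,x_0)$ of a failing cluster shows heads. Put $\hat S_{k_0}:=S$. Keep $x\in\hat S_k$ in $\hat S_{k+1}$ if one of the following holds.
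\begin{enumerate}
\item Some $y\in\hat S_k$ has $L^{0.8}/2<|x-y|\le2L^{1.1}$.
\item $\Lambda(x,L^{0.8})$ contains more than $L^{0.001}$ points of $\hat S_k$.
\item A coin of level $k$ in $\Lambda(x,L^{0.8})$ shows heads.
\end{enumerate}
By induction, $S_k\subset\hat S_k$. Indeed, if none of the three holds for $x\in S_k$, then $S_k\cap\Lambda(x,L^{0.8}/2)$ is a passing cluster.

The event $x\in\hat S_k$ depends only on variables within distance $L_k^{0.74}$ of $x$. Let $p_k$ be the supremum of its probability over $x$, and assume the bound up to level $k$. Case (1) has probability at most $25L^{2.2}p_k^2$, and case (3) at most $9L^{1.6}\exp(-L^{0.85})$.

In case (2), put $j:=\max\{k_0,k-22\}$, so that $p_j\le L^{-13}$. Among the points in question we can select $L^{0.0007}$ for which membership in $\hat S_j$ is independent. So this case has probability at most $(9L^{1.6-13})^{L^{0.0007}}$. The sum of the three bounds is at most $L_{k+1}^{-10^5}$.
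\end{proof}

\section{The Infinite-Volume Ground State}
\label{sec:state}

For $k\ge k_0$, let $\cG_k$ be the event that $S_j\cap\Lambda(0,L_j^{30})=\emptyset$ for all $j\ge k$. By Corollary~\ref{cor:prob}, $\mathbb P(\cG_k)\ge1-1/L_k$.

On $\cG_k$, no zone of a level $j\ge k$ meets $\Lambda(0,L_k^{20})$. In this square the reference therefore no longer changes, and Proposition~\ref{prop:elim}(1) gives
\begin{equation}\label{cauchy}
\nm{\tau_j\tau_k^{-1}(A)-A}\le2e^{-L_k/3}\nm A\qquad\text{for }j\ge k,\ A\in\cB_{\Lambda(0,L_k^{20})}.
\end{equation}
Together with (d), this shows that the states $\langle\tau_k(\cdot)\rangle$, taken with the reference of level $k$, converge almost surely to a state $\omega$. On $\cG_k$,
\begin{equation}\label{close}
|\omega(\tau_k^{-1}A)-\langle A\rangle|\le2e^{-L_k/3}\nm A\qquad\text{for }A\in\cB_{\Lambda(0,L_k^{20})}.
\end{equation}

Call a random ground state \emph{stationary} if its joint law with the disorder is invariant under vertical translations. Such states exist, as limit points of the ground states on finite cylinders. This is the metastate construction of \cite{AW}.

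\begin{prop}\label{prop:unique}
Every stationary ground state equals $\omega$ almost surely.
\end{prop}

\begin{proof}
Let $\varrho$ be stationary, and take the tilings independent of it. The state $\varrho_k:=\varrho\circ\tau_k^{-1}$ is a ground state of $N_k+V$, where $V$ consists of $F_k$ and the pieces of the pending terms. Fix $y$, and let $\Gamma$ be the vertical segment of length $L_k^{19}$ which starts at $y$. On $\cG_k$ with $k$ large, the sum over $V_B$ in Lemma~\ref{lem:clean} is at most one, by (a), (c) and \eqref{pieces}. Also $c_0\le L_k^{10}+1$. Hence
\[
\sum_{x\in\Gamma}\gamma_x\varrho_k(\chi_x)\le3L_k^{10}.
\]
By stationarity, $\mathbb E\,\gamma_y\varrho_k(\chi_y)\le3L_k^{-9}+1/L_k$, which tends to zero.

Now fix $j$ and $y\in\Lambda(0,L_j^{20})$. On $\cG_j$, the numbers $\gamma_y$ are bounded below uniformly in $k\ge j$, by (b). So $\varrho_k(\chi_y)\to0$ in probability on $\cG_j$. By \eqref{cauchy}, $\varrho_j(\chi_y)\le2e^{-L_j/3}$ almost surely on $\cG_j$. Thus $\varrho_j$ is within $e^{-L_j/7}$ of the reference state on $\cB_{\Lambda(0,L_j^{20})}$. Let $j\to\infty$, and use (d).
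\end{proof}

In particular, $\omega$ is a ground state, and it is a covariant function of the disorder alone. The next observation will be used three times. Consider a sequence of stationary ground states, of models on the plane or on growing tori, whose couplings converge locally to those of our model. Every limit point of the joint laws is a stationary ground state. So the states converge to $\omega$ in probability.

\section{Decay of the Response Functions}
\label{sec:corr}

We work in the GNS representation of $\omega$. Put $\hat A:=A-\omega(A)$, let $P_E$ be the spectral projection of $\bH$ for $[0,E]$, and define
\[
\dl A;B\dr:=\langle\hat A\Omega,\bH^{-2}\hat B\Omega\rangle .
\]

\begin{prop}\label{prop:corr}
Assume $\cG_k$. Let $A$ and $B$ be even operators of norm at most one, supported in $\Lambda(x,L)$ and $\Lambda(y,L)$, where $|x|,|y|\le L^{18}$. Then
\begin{equation}\label{spec}
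\nm{P_E\hat A\Omega}\le E^3\qquad\text{for }0\le E\le\exp(-L^{0.62}).
\end{equation}
In particular, $\nm{\bH^{-2}\hat A\Omega}\le\exp(3L^{0.62})$. If $|x-y|\ge L^{1.1}$, then
\begin{equation}\label{clus}
|\omega(\hat A\hat B)|+|\dl A;B\dr|\le e^{-L/10}.
\end{equation}
\end{prop}

\begin{proof}
Approximate $\tau_k(A)$ in $\cB_{\Lambda(x,r)}$, and apply Lemma~\ref{lem:solve} four times in succession. Let $K_1,\dots,K_4$ be the resulting operators, pulled back by $\tau_k^{-1}$, and put $K_0:=A$. Then $\nm{K_i}\le\gamma_*^{-i}$ and $\tau_k(K_i)\in\cB_{\Lambda(x,5r)}$ for $i\ge1$.

By \eqref{close}, $\Omega$ lies in the range of $\tau_k^{-1}(\Pi_{\Lambda(x,6r)})$, up to $2e^{-L/6}$. The terms of $F_k$ and the pending pieces which meet this square have total norm at most $\poly\cdot e^{-L}$. Projecting orthogonally to $\Omega$, we obtain
\begin{equation}\label{chain}
\bH K_i\Omega=\hat K_{i-1}\Omega+O(e^{-L/7}),\qquad i=1,\dots,4.
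\end{equation}
Hence $\nm{P_E\hat A\Omega}\le2E^4\gamma_*^{-4}+O(e^{-L/7})$ for $E\le1$. This is at most $E^3$ for $\exp(-L_{k+1}^{0.62})\le E\le\exp(-L_k^{0.62})$. The same argument applies at all higher levels, which proves \eqref{spec}.

By \eqref{chain} and the bounds on $\bH^{-1}\hat B\Omega$ and $\bH^{-2}\hat B\Omega$, we have
\[
\dl A;B\dr=\omega(K_2^*\hat B)+O(e^{-L/8}).
\]
The reference state factorizes on disjoint squares. So \eqref{close} gives \eqref{clus}.
\end{proof}

Say that an even operator is \emph{localized at $x$} if it is a sum of even operators $A_s$, supported in $\Lambda(x,s)$, with $\nm{A_s}\le Ce^{-s/2}$. For $A$ localized at $x$ and $B$ localized at $y$, we have on $\cG_k$
\begin{equation}\label{decay}
|\dl A;B\dr|\le C_k\exp(-|x-y|^{1/2})\qquad\text{if }|x|,|y|\le(2+|x-y|)^{10}.
\end{equation}
Here $C_k$ depends only on $k$ and $C$. To see this, take the largest $j\ge k$ with $L_j^{1.1}\le|x-y|$, so that $L_j\ge|x-y|^{0.6}$. Pairs of terms with both radii at most $L_j$ are covered by \eqref{clus}. If the larger radius is $s>L_j$, use \eqref{spec} at the first level with $L_i\ge s$. This costs $\exp(3s^{0.93})$, which is absorbed by $e^{-s/2}$. The remaining bounded distances $|x-y|<L_k^{1.1}$ are covered by \eqref{spec} in the same way.

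The currents $j_X^{(a)}$ can be grouped into operators localized at the points of the line $x^{(a)}=0$. Similarly, $J(\Gamma_{\mathcal M})$ is a sum of operators localized on the boundary of $\Gamma_{\mathcal M}$. By \eqref{spec} and \eqref{decay}, the three limits in \eqref{sigma} exist, and
\begin{equation}\label{double}
\sigma_{12}=-2\,{\rm Im}\sum_{X,X'}\dl j_X^{(1)};j_{X'}^{(2)}\dr .
\end{equation}
The series converges absolutely. On $\cG_k$, the rates of convergence depend only on $k$.

\begin{lem}\label{lem:deform}
The value \eqref{double} is unchanged if the half-plane charge which defines one of the two currents is changed by $\sum_y\mathcal E_y$. Here $y$ runs along the corresponding line, and the $\mathcal E_y$ are uniformly bounded and uniformly local even Hermitian operators which commute with all $n_x$.
\end{lem}

\begin{proof}
Consider the first current. It changes by $\sum_yi[H,\mathcal E_y]$, and \eqref{decay} allows us to sum over $y$ last. By \eqref{decay} again, the contribution of a single $y$ is the limit as $\mathcal M\to\infty$ of
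\[
-2\,{\rm Im}\,\dl i[H,\mathcal E_y];i[H,Q(\Gamma_{\mathcal M})]\dr=i\,\omega\bigl([\mathcal E_y,Q(\Gamma_{\mathcal M})]\bigr)=0.
\]
For the second current, exchange the two directions.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Put $\omega_\mu:=\omega$ for $\mathcal D=\ze^2$. Part (i) follows from the observation after Proposition~\ref{prop:unique}. Part (ii) follows from \eqref{clus}, at the largest level with $L^{1.1}\le|x-y|$.

For (iii), let $\sigma(n)$ be the Hall conductance for $\mathcal D=\{x^{(1)}\le n\}$. Thus $\sigma(-\infty)$ belongs to the pure host, and $\sigma(+\infty)$ to the system \eqref{ham}. By Lemma~\ref{lem:deform}, the line $x^{(1)}=0$ may be shifted without changing \eqref{double}. So the law of $\sigma(n)$ is the same for all finite $n$.

As $n\to\pm\infty$, the ground states converge in probability to those for $n=\pm\infty$, and hence so does $\tilde\sigma(\eta,\mathcal M,\mathcal N)$. The limits in \eqref{sigma} converge in probability uniformly in $n$. Therefore $\sigma(n)\to\sigma(\pm\infty)$ in probability. It follows that $\sigma(+\infty)$ has the same law as the constant $\sigma(-\infty)$.

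It remains to prove (iv). Continuity of $\rho$ follows from the observation after Proposition~\ref{prop:unique}. For a square $\Lambda$, let $H_\Lambda(\mu)$ be the sum of the terms supported in $\Lambda$, and $\mathcal E_\Lambda(\mu)$ its lowest eigenvalue. The function $f(\mu):=\lim\mathbb E\,\mathcal E_\Lambda(\mu)/|\Lambda|$ is concave. Replacing the state in $\Lambda$ by a lowest eigenvector is a local operation. Hence
\begin{equation}\label{nearmin}
\omega_\mu(H_\Lambda(\mu))\le\mathcal E_\Lambda(\mu)+C|\Lambda|^{1/2}.
\end{equation}
So $\omega_\mu$ has the minimal mean energy $f(\mu)$, and $-\rho(\mu)$ is a supergradient of $f$. In particular, $\rho$ is nondecreasing. Suppose that $\rho(\mu_1)=\rho(\mu_2)$ for some $\mu_1<\mu_2$. Then $\omega_{\mu_1}$ also has the minimal mean energy at $\mu_2$.

Let $f_0(t)$ be the mean ground-state energy without impurities, at chemical potential $t$. It stays within a constant of $\min(-tn_0)$. Hence it is not affine on $[-t_0,t_0]$, for some $t_0$ depending only on the host. Then it is not affine on some interval $[t,t+\mu_2-\mu_1]$ which meets $[-t_0,t_0]$. Put $v_1:=t_0+3u_0$ and $v:=\mu_1-t$, so that $|v|\le v_1$.

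Fix a large square $\Lambda$. With positive probability, all its sites are impurities, all its $V_x$ are close to $vn_x$, and all $\xi_{X,j}$ with $X\subset\Lambda$ are close to zero. On this event,
\[
2\mathcal E_\Lambda\Bigl(\frac{\mu_1+\mu_2}2\Bigr)-\mathcal E_\Lambda(\mu_1)-\mathcal E_\Lambda(\mu_2)\ge c|\Lambda|,
\]
with $c>0$ independent of $\Lambda$. Since $H_\Lambda(\mu)$ is affine in $\mu$, this and \eqref{nearmin} give
\[
\omega_{\mu_1}(H_\Lambda(\mu_2))\ge\mathcal E_\Lambda(\mu_2)+c|\Lambda|-C|\Lambda|^{1/2}.
\]
Tile the plane with translates of $\Lambda$. In each tile where the event occurs, replace $\omega_{\mu_1}$ by a lowest eigenvector of $H_\Lambda(\mu_2)$. The boundary terms cost $O(|\Lambda|^{1/2})$ per tile. So the mean energy at $\mu_2$ falls below $f(\mu_2)$, which is a contradiction.\qed

\appendix

\section{Proof of Proposition~\ref{prop:elim}}
\label{app:elim}

Put $M:=e^{L/100}$, $\epsilon:=e^{-L/2}$ and $R:=\lceil20L^{3/2}/a\rceil$. By \eqref{db} and \eqref{stiff}, $\nm N_a\le M$. Call a term \emph{short} if its rectangle has diameter at most $R$, and \emph{long} otherwise.

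\emph{The generator.} Let $\Psi$ be a Hermitian sum of short terms. For each $B$, let $\varphi_B$ be the vector of Lemma~\ref{lem:res} for $A=\Psi_B$, $Z=B^R$ and $m=16a$. Write $\varphi_B=\sum_{s=0}^R\varphi_{B,s}$, with $\varphi_{B,0}\in\cK_B$ and $\varphi_{B,s}\in\cK_{B^s}\ominus\cK_{B^{s-1}}$. Then
\[
\nm{\varphi_{B,s}}\le\poly\cdot e^{9L/1000}e^{-4as}\nm{\Psi_B}.
\]
Let $K_{B,s}\in\cB_{B^s}$ act on $\cK_{B^s}$ as $|\varphi_{B,s}\rangle\langle0|-|0\rangle\langle\varphi_{B,s}|$. Put $K_B:=\sum_sK_{B,s}$ and $K:=\sum_BK_B$. Then $K$ is anti-Hermitian and real-linear in $\Psi$, its terms have diameter at most $3R$, and $\nm K_a\le M\nm\Psi_a$. By construction,
\begin{equation}\label{YB}
Y_B:=\Psi_B-\langle\Psi_B\rangle+[K_B,N_{B^R}]\qquad\text{satisfies}\qquad Y_B|0\rangle=0.
\end{equation}

\emph{The automorphism.} Tile the plane by cells of side $4R$, colored periodically with four colors. Assign each term of $K$ to the cell of its lower left corner. Terms from different cells of the same color have disjoint supports. Let $\alpha$ be the product, over the four colors, of the conjugations by the exponentials of the cell sums. It enlarges supports by at most $28R$.

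Assume $\nm\Psi_a\le2\epsilon$, and let $A\in\cB_B$ with $\diam B\le100R$. Expand $\alpha^{\pm1}(A)$ in nested commutators with the terms of $K$, and assign each commutator to the smallest rectangle containing its factors. The diameter of this rectangle is at most the sum of their diameters. Only terms of $K$ inside $B^{28R}$ occur, and their total weighted norm is $\beta\le\poly\cdot\nm K_a$. So the commutators of order $j$ have total weighted norm at most
\begin{equation}\label{series}
\frac{(2\beta)^j}{j!}e^{a\diam B}\nm A .
\end{equation}
This proves (2) for $s<14R$. For larger $s$, $\alpha^{\pm1}(A)\in\cB_{\Lambda(y,3s)}$, and (2) is immediate. Property (1) holds because the gates which act on $A$ have generators of total norm at most $\poly\cdot M\epsilon$. If $\diam B>100R$, we assign $\alpha(A)$ and $[K,A]$ to $B^{28R}$, whose diameter is at most $1.56\diam B$.

\emph{The fixed point.} These rules define the sum of local terms
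\[
\mathcal R(\Psi):=\alpha(N+F)-N-F-[K,N].
\]
Its short part comes only from short terms of $N+F$. It consists of commutators of order at least two with $N$, and of order at least one with $F$. It vanishes at $\Psi=0$. By \eqref{series}, it is Lipschitz on the ball $\nm\Psi_a\le2\epsilon$, with constant $\poly\cdot M^3\epsilon<1/2$. So the equation $\Psi=(F+\mathcal R(\Psi))_{\rm short}$ has a solution in this ball. For this solution, up to a constant,
\[
\alpha(N+F)=N+\sum_BY_B+F',\qquad F':=(F+\mathcal R(\Psi))_{\rm long}+\sum_B[K_B,N-N_{B^R}].
\]
All terms of $F'$ are long, and $\nm{F'}_{a/2}\le M^3$. Therefore $\nm{F'}_{a/4}\le M^3e^{-aR/4}\le\exp(-L^{3/2})$.

\emph{The new normal form.} In \eqref{YB}, keep only the commutators of $K_{B,s}$ with terms of diameter at most $t-s$. This gives a Hermitian $Y_{B,t}\in\cB_{B^t}$ with $\nm{Y_B-Y_{B,t}}\le M^3e^{-at}\nm{\Psi_B}$. Since $Y_B|0\rangle=0$, the same bound holds for $\nm{Y_{B,t}\Pi_{B^t}}$. So $(1-\Pi_{B^t})Y_{B,t}(1-\Pi_{B^t})$ approximates $Y_B$ within three times this bound. Telescoping in $t$, we obtain
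\[
\sum_BY_B=\sum_BG_B,\qquad G_B=G_B^*\in\cB_B,\quad G_B\Pi_B=0,\quad\nm G_{a/4}\le M^4\epsilon .
\]
Add the positive operator $G_B+\nm{G_B}\sum_{x\in B}\chi_x$ to $p_B$, and subtract $\sum_{B\ni x}\nm{G_B}$ from $\gamma_x$. The result $N'$ is a normal form. At the rate $a/100$, the old terms contribute at most $\gamma_x/4$ to the left side of \eqref{stiff}, by convexity. The new terms contribute at most $e^{-L/3}$, which is much smaller than $\gamma_x$.\qed

\section{Proof of Proposition~\ref{prop:ind}(c) and (d)}
\label{app:geo}

Suppose that $d_j(x,y)\ge a_j|x-y|-b_j$ with $1/2\le a_j\le1$ and $b_j\le r_j$. The zones of level $j$ have diameter at most $400r_j$. They are at distance at least $0.9L_j^{1.1}$ from one another and from $S_{j+1}$. Take a shortest path for $d_{j+1}$ which visits $i$ of them, each once. Its length $d$ satisfies
\[
d\ge a_j|x-y|-401r_j(i+1)\qquad\text{and}\qquad d\ge(i-1)L_j^{1.1}/4 .
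\]
So we may take $a_{j+1}=a_j/(1+L_j^{-0.05})$ and $b_{j+1}=802r_j\le L_{j+1}^{0.7}$. Since $a_0=1$ and $L_0$ is large, all $a_j$ are at least $1/2$.

Now let $x\in S_{j+1}$. If the shortest path meets no zone of level $j$, the bound $|x-y|/4$ holds by induction. Otherwise its length is at least $L_j^{1.1}/5$, again by induction. This suffices for $|x-y|\le0.8L_j^{1.1}$. For larger $|x-y|$, use $d\ge|x-y|/2-802r_j$. This proves (c).

For (d), fix $y$, and put $s_0:=\max\{1,\min\{\dist(y,S_k),L_k^{0.7}\}\}$. Let $\nm A_{y,a}$ be the infimum of $\sum_ie^{as_i}\nm{A_i}$ over the decompositions $A=\sum_iA_i$ with $A_i\in\cB_{\Lambda(y,s_i)}$ and $s_i\ge s_0$. Let $a\le10^{-8}/\ell_{k-1}$.

Each automorphism $\alpha^{\pm1}$ of a level below $k$ maps $\nm\cdot_{y,a}$ to $\nm\cdot_{y,a/3}$ with norm at most $2$, by Proposition~\ref{prop:elim}(2). The same holds for the conjugation by the unitaries $W$ of a level $j<k$. Indeed, if $s\ge100r_j$, it maps $\cB_{\Lambda(y,s)}$ into $\cB_{\Lambda(y,3s)}$. If $s_0\le s<100r_j$, then $\Lambda(y,s)$ contains a point of $S_k$ and therefore meets no zone of level $j$. Finally, $\tau_0^{\pm1}$ loses only constant factors, by Definition~\ref{def}. Hence
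\[
\nm{\tau_k^{\pm1}(A)}_{y,\,a/(C9^k)}\le C4^k\nm A_{y,a}.
\]
Take $a=10^{-8}/\ell_{k-1}$. Since $\ell_k=A_0^{2k-1}\ell_{k-1}$, this gives (d) for large $A_0$.\qed

\section{Proof of Theorem~\ref{thm:host}}
\label{app:host}

We follow the idea of Levin, Burnell, Koch-Janusz and Stern \cite{LBKS}, who placed fractionally charged fermions of a solvable gauge theory in topological bands.

\subsection{The host}

Let $h$ be a translation-invariant nearest-neighbor hopping matrix with $w$ orbitals per site and $0\notin{\rm spec}\,h$. Let $P$ be its negative spectral projection, and $\theta^{(a)}$ the indicator of $\{x^{(a)}\ge0\}$. The Chern number
\[
{\rm Ch}:=-2\pi i\,{\rm Tr}\,P\bigl[[P,\theta^{(1)}],[P,\theta^{(2)}]\bigr]
\]
is an integer \cite{ASS}. The two-band model of \cite{QWZ} has ${\rm Ch}=\pm1$, so direct sums give every integer.

The matter at $x$ consists of two species of fermions $f_x=(f_{1,x},f_{2,x})$, each with $w$ orbitals, and a spin with integer values $|s_x|\le2w+2g$. Let $N_{1,x}$ and $N_{2,x}$ be the fermion numbers, and put
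\[
G_x:=N_{1,x}+N_{2,x}-(\dv E)_x,\qquad n_x:=q_0s_x+q_1N_{1,x}+q_2N_{2,x},
\]
with integers $q_0,q_1,q_2$. Let $C_x$ be the projection onto $s_x=0$ and $G_x\equiv0$ modulo $g$. Let $C_\square$ be the projection onto vanishing flux through the plaquette $\square$, multiplied by the $C_x$ of its four corners.

Choose, covariantly under translations, a shortest path between any two sites, the same for both directions. Let $U_{xy}$ be the product of the shifts along it, oriented so that $f_x^\dagger U_{xy}f_y$ preserves all $G_z$ modulo $g$. For a kernel $k$, write $k^U(x,y):=U_{xy}k(x,y)$. With $\mathfrak h:=h\oplus(-h)$ and a large constant $\Delta$, put
\[
H':=\Delta\sum_\square(1-C_\square)+\sum_{x,y}C_xC_y\,f_x^\dagger\,\mathfrak h^U(x,y)f_y .
\]
Let $\mathcal S$ be the automorphism implemented by the commuting local unitaries which add $\lfloor G_x/g\rfloor$ to $s_x$, cyclically. The host is $H_{\rm host}:=\mathcal S(H')$.

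The projection $\mathcal S(C_x)$ imposes $gs_x=G_x$. So every term of $H_{\rm host}$ commutes with all $gs_x-G_x$. It also conserves the number of each species. Since
\begin{equation}\label{frac}
n_x=e_1N_{1,x}+e_2N_{2,x}-\frac{q_0}g(\dv E)_x+\frac{q_0}g(gs_x-G_x),\qquad e_a:=q_a+\frac{q_0}g,
\end{equation}
every term is neutral. The fermions carry the fractional charges $e_1$ and $e_2$.

\subsection{Admissibility}

Let
\[
R:=\begin{pmatrix}1-P&P\\P&1-P\end{pmatrix}=e^{i\pi A},\qquad A:=(1-R)/2 .
\]
Then $R\,\mathfrak h\,R=|h|\oplus(-|h|)=:k$. The kernels of $A$ and $k$ decay exponentially, since they are built from functions of $h$ which are analytic near its spectrum. Let $\mathcal T$ be the time-$\pi$ evolution generated by $\sum f_x^\dagger A^U(x,y)f_y$, and put $\tau_0:=\mathcal T\circ\mathcal S^{-1}$. The Lieb--Robinson bound gives the first condition of Definition~\ref{def}.

As the reference, take $s_x=0$, $N_{1,x}=0$, $N_{2,x}=w$, $G_x\equiv0$ and no flux. Let $z_x$ be the projection onto the labels at $x$ for which $C_x=0$ or the flux does not vanish. The automorphism $\mathcal T$ fixes all $z_x$ and $C_\square$.

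Call a translation-invariant, exponentially decaying sum of Hermitian terms \emph{inessential} if each term commutes with the $z_x$ and vanishes when $z_x=0$ throughout its rectangle. Such a sum becomes a sum of positive terms which annihilate the reference when we add $C\sum_xz_x$, with $C$ large. The first sum in $H'$ supplies this for large $\Delta$, because $1-C_\square\ge z_x$ at the lower left corner $x$. So we may work modulo inessential sums. In particular, we may drop the factors $C_xC_y$, and we may change the paths in $U_{xy}$ within a rectangle.

The $U_b$ commute with each other and can be treated as numbers. Thus $\mathcal T$ maps the hopping kernel $\mathfrak h^U$ to $e^{i\pi A^U}\mathfrak h^Ue^{-i\pi A^U}$. Consider its $(x,y)$ entry, and the same entry computed with $A$ and $\mathfrak h$ restricted to $\Lambda(x,s)$, $s\ge|x-y|$. By the exponential series, they differ by at most $Ce^{-cs}$, uniformly in $U$. If there is no flux in $\Lambda(x,s)$, the restricted entry equals $U_{xy}$ times its value at $U=1$. Telescoping in $s$, we see that the rotated hopping term equals $\sum f_x^\dagger k^U(x,y)f_y$, up to an inessential sum.

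Write $|h|=2\gamma+\mathfrak s^2$, where $4\gamma:=\min\{1,\min{\rm spec}|h|\}$ and $\mathfrak s\ge0$. The kernel $\mathfrak s$ decays exponentially. Let $\mathfrak s_0$ be its truncation at a large range. Up to an inessential sum, the part of the first species is then the sum of
\[
2\gamma\sum_xN_{1,x},\qquad\sum_z\bigl(\mathfrak s_0^Uf_1\bigr)_z^\dagger\bigl(\mathfrak s_0^Uf_1\bigr)_z,
\]
and a small, exponentially decaying hopping term. The second sum consists of positive terms which annihilate the reference. The small hopping terms become so when we borrow at most $\gamma N_{1,x}$ at each site. The second species is treated in the same way, with holes in place of particles. Finally,
\[
\chi_x\le z_x+N_{1,x}+(w-N_{2,x}),
\]
and all these operators commute. This gives a normal form with $\gamma_x=\gamma$.

\subsection{The conductance}

The state $\langle\tau_0(\cdot)\rangle$ is a translation-invariant ground state. By Proposition~\ref{prop:unique}, it is the state $\omega$ of the pure host. It satisfies all the constraints and has no flux. On fermion bilinears joined by $U_{xy}$, and on their products, it is the Fermi sea with projection $P\oplus(1-P)$.

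The last term of \eqref{frac} carries no current. Summed over a half-plane, the divergence term gives diagonal local operators along the boundary line. So Lemma~\ref{lem:deform} lets us replace $n_x$ by $e_1N_{1,x}+e_2N_{2,x}$ in the first current. Its proof applies equally to this new conserved charge, and allows the same replacement in the second current.

The new currents preserve the constraints and the flux. They act on $\Omega$ as the currents of free fermions, and $\bH$ acts on the resulting particle-hole pairs as the free Hamiltonian. For a species with projection $P$ and charge $e_a$, the sum \eqref{double} is
\[
-2e_a^2\,{\rm Im}\,{\rm Tr}\,P\theta^{(1)}(1-P)\theta^{(2)}P=e_a^2\,{\rm Ch}/2\pi .
\]
The projection $1-P$ has the opposite Chern number. Therefore
\[
\sigma_{12}=\frac{\rm Ch}{2\pi}\,(e_1^2-e_2^2).
\]
For $\nu=p/q$ with $q\ge1$, take ${\rm Ch}=p$, $g=8q$ and $(q_0,q_1,q_2)=(2,1,-1)$. Then $e_1^2-e_2^2=8/g$, so that $\sigma_{12}=\nu/2\pi$, and the parity of the charge is the fermion parity. This proves the theorem. The smaller choice ${\rm Ch}=1$, $g=3$ and $(q_0,q_1,q_2)=(1,-1,0)$ gives the charges $-2/3$ and $1/3$, and $\nu=1/3$.\qed

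\begin{thebibliography}{99}

\bibitem{AG} Aizenman, M., Graf, G. M.: Localization bounds for an electron gas. J. Phys. A {\bf 31} (1998), 6783--6806.

\bibitem{AW} Aizenman, M., Wehr, J.: Rounding effects of quenched randomness on first-order phase transitions. Commun. Math. Phys. {\bf 130} (1990), 489--528.

\bibitem{ASS} Avron, J. E., Seiler, R., Simon, B.: Charge deficiency, charge transport and comparison of dimensions. Commun. Math. Phys. {\bf 159} (1994), 399--422.

\bibitem{BBDF} Bachmann, S., Bols, A., De Roeck, W., Fraas, M.: Rational indices for quantum ground state sectors. J. Math. Phys. {\bf 62} (2021), 011901.

\bibitem{BCFO} Bachmann, S., Corbelli, M., Fraas, M., Ogata, Y.: Tensor category describing anyons in the quantum Hall effect and quantization of conductance. arXiv:2410.04736.

\bibitem{BDDF} Bachmann, S., De Roeck, W., Donvil, B., Fraas, M.: Stability of invertible, frustration-free ground states against large perturbations. arXiv:2110.11194.

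\bibitem{BGP} Bachmann, S., Goller, L., Porta, M.: Emergent anyons in a weakly interacting gauged Chern insulator. arXiv:2611.14658.

\bibitem{BES} Bellissard, J., van Elst, A., Schulz-Baldes, H.: The noncommutative geometry of the quantum Hall effect. J. Math. Phys. {\bf 35} (1994), 5373--5451.

\bibitem{BHM} Bravyi, S., Hastings, M. B., Michalakis, S.: Topological quantum order: stability under local perturbations. J. Math. Phys. {\bf 51} (2010), 093512.

\bibitem{CKP} Campanino, M., Klein, A., Perez, J. F.: Localization in the ground state of the Ising model with a random transverse field. Commun. Math. Phys. {\bf 135} (1991), 499--515.

\bibitem{Dr} Drouot, A.: Fractional Hall conductance in quantum spin systems. arXiv:2612.10740.

\bibitem{FS} Fr\"ohlich, J., Spencer, T.: Absence of diffusion in the Anderson tight binding model for large disorder or low energy. Commun. Math. Phys. {\bf 88} (1983), 151--184.

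\bibitem{GMP} Giuliani, A., Mastropietro, V., Porta, M.: Universality of the Hall conductivity in interacting electron systems. Commun. Math. Phys. {\bf 349} (2017), 1107--1161.

\bibitem{HM} Hastings, M. B., Michalakis, S.: Quantization of Hall conductance for interacting electrons on a torus. Commun. Math. Phys. {\bf 334} (2015), 433--471.

\bibitem{Im} Imbrie, J. Z.: On many-body localization for quantum spin chains. J. Stat. Phys. {\bf 163} (2016), 998--1048.

\bibitem{KS} Kapustin, A., Sopenko, N.: Hall conductance and the statistics of flux insertions in gapped interacting lattice systems. J. Math. Phys. {\bf 61} (2020), 101901.

\bibitem{Ki} Kitaev, A. Yu.: Fault-tolerant quantum computation by anyons. Ann. Phys. {\bf 303} (2003), 2--30.

\bibitem{Ko1} Koma, T.: Widths of the Hall conductance plateaus. J. Stat. Phys. {\bf 130} (2008), 843--934.

\bibitem{Ko2} Koma, T.: Topological current in fractional Chern insulators. Preprint, arXiv (2015).

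\bibitem{Ku} Kunz, H.: The quantum Hall effect for electrons in a random potential. Commun. Math. Phys. {\bf 112} (1987), 121--145.

\bibitem{La} Laughlin, R. B.: Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations. Phys. Rev. Lett. {\bf 50} (1983), 1395--1398.

\bibitem{LBKS} Levin, M., Burnell, F. J., Koch-Janusz, M., Stern, A.: Exactly soluble models for fractional topological insulators in two and three dimensions. Phys. Rev. B {\bf 84} (2011), 235145.

\bibitem{MMMTW} Marcelli, G., Miyao, T., Monaco, D., Teufel, S., Wesle, M.: The colored Hofstadter butterfly as a many-body quantum Hall phase diagram. arXiv:2606.26256.

\bibitem{Ma} Mastropietro, V.: Localization in the ground state of an interacting quasi-periodic fermionic chain. Commun. Math. Phys. {\bf 342} (2016), 217--250.

\bibitem{NSY} Nachtergaele, B., Sims, R., Young, A.: Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems. Contemp. Math. {\bf 717} (2018), 93--115.

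\bibitem{OAI} OpenAI: Uniform stability of the spherical Laughlin gap. Preprint (2026), github.com/openai/math.

\bibitem{PMG} Porta, M., Mastropietro, V., Giuliani, A.: Response functions of many-body condensed matter systems. arXiv:2308.11282.

\bibitem{QWZ} Qi, X.-L., Wu, Y.-S., Zhang, S.-C.: Topological quantization of the spin Hall effect in two-dimensional paramagnetic semiconductors. Phys. Rev. B {\bf 74} (2006), 085308.

\bibitem{TSG} Tsui, D. C., Stormer, H. L., Gossard, A. C.: Two-dimensional magnetotransport in the extreme quantum limit. Phys. Rev. Lett. {\bf 48} (1982), 1559--1562.

\bibitem{We} Wegner, F.: Bounds on the density of states in disordered systems. Z. Phys. B {\bf 44} (1981), 9--15.

\end{thebibliography}
\end{document}
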